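\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\im}{\mathrm i}
\newcommand{\df}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\am}{\mathfrak a}
\newcommand{\qf}{\mathfrak q}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\smallskip\emph{Step #1.}}

\title[The stochastic NLS in arbitrary domains]{The stochastic nonlinear Schr\"odinger equation in arbitrary domains: existence, uniqueness and non-uniqueness}
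\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct global martingale solutions of the nonlinear Schr\"odinger equation with conservative multiplicative noise on every Riemannian manifold and for every defocusing power. We then determine the dimensions in which the subcritical Dirichlet problem is uniquely solvable on all domains. In the plane, pathwise uniqueness holds for every open set and every power. In each dimension $d\ge3$ and for each subcritical power, there is a bounded domain on which uniqueness fails, already without noise. The planar result rests on a Strichartz estimate whose constant does not depend on the domain. The counterexample is a chain of ever smaller rooms along which an instability arrives from infinity in arbitrarily short time.
\end{abstract}
\maketitle

\section{Introduction}

We consider the stochastic nonlinear Schr\"odinger equation (NLS)
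\begin{equation}\label{NLS}
\df u=\big(-\im Au-\im F(u)\big)\df t-\im\sum_{m=1}^\infty e_mu\circ\df\beta_m,\qquad u(0)=u_0,\qquad F(z)=\lambda|z|^{\alpha-1}z,
\end{equation}
with $\alpha>1$ and $\lambda=\pm1$, on a smooth Riemannian manifold $M$ without boundary. We do not require completeness, so every open subset of $\R^d$ is allowed. The operator $A\ge0$ is the Dirichlet Laplacian with energy space $E_A=H^1_0(M)$ or the Neumann Laplacian with $E_A=H^1(M)$. The $\beta_m$ are independent Brownian motions. Throughout, the coefficients $e_m\in H^1_{\rm loc}(M)$ are real-valued and satisfy
\begin{equation}\label{noise}
\sum_me_m^2\in L^\infty(M),\qquad \sum_m\norm{v\nabla e_m}_2^2\le C\norm v_{E_A}^2\quad\text{for }v\in E_A.
\end{equation}
We put $V=E_A\cap L^{\alpha+1}(M)$. Our first result needs no geometric hypothesis.

\begin{Theorem}\label{existence}
Let $u_0\in V$ and $T>0$, and assume i) or ii).
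\begin{itemize}
\item[i)] $\lambda=1$, and $\alpha>1$ is arbitrary.
\item[ii)] $\lambda=-1$, and there are $\theta<1$ and $C>0$ such that
\begin{equation}\label{GN}
\tfrac1{\alpha+1}\norm v_{\alpha+1}^{\alpha+1}\le\tfrac\theta2\norm{\nabla v}_2^2+C\qquad\text{for all $v\in E_A$ with }\norm v_2=\norm{u_0}_2.
\end{equation}
\end{itemize}
Then \eqref{NLS} has a martingale solution on $[0,T]$. Its paths are continuous in $L^2(M)$ and weakly continuous in $V$, its mass $\norm{u(t)}_2$ is constant, and $\E\sup_{t\le T}\norm{u(t)}_V^q<\infty$ for all $q<\infty$.
\end{Theorem}

Hornung \cite{H}, building on \cite{BHW1}, proved this for the Dirichlet Laplacian on domains, the Neumann Laplacian on Lipschitz domains, $\R^d$, and complete manifolds with positive injectivity radius, bounded geometry and nonnegative Ricci curvature. He required $\alpha<1+4/(d-2)_+$ in the defocusing case and $\alpha<1+4/d$ in the focusing case. Theorem~\ref{existence} removes the geometric conditions and the upper bound on defocusing powers. It also includes the mass-critical focusing equation below the ground state mass; see Section~\ref{examples}.

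One would like to add that the solution is unique, at least for subcritical powers. For the Dirichlet problem on general domains, the next two theorems show that this is true precisely when $d\le2$. The case $d=1$ is elementary, because $H^1_0\subset L^\infty$.

\begin{Theorem}\label{plane}
Let $M\subset\R^2$ be any open set, let $A$ be the Dirichlet Laplacian, and let $\alpha>1$, $\lambda=\pm1$. Every martingale solution of \eqref{NLS} has paths in $C([0,T];H^1_0(M))\cap L^p(0,T;L^\infty(M))$ for all $p<\infty$, and pathwise uniqueness holds. Hence, under i) or ii), there is a unique probabilistically strong solution.
\end{Theorem}

\begin{Theorem}\label{counter}
Let $d\ge3$, $1<\alpha<1+\frac4{d-2}$ and $\lambda=\pm1$. There are a bounded domain $M\subset\R^d$ and data $u_0\in H^1_0(M)$ of arbitrarily small norm such that the Dirichlet problem
\[
\im\partial_tu=-\Delta u+\lambda|u|^{\alpha-1}u,\qquad u(0)=u_0,
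\]
has two solutions in $L^\infty(0,\infty;H^1_0(M))\cap C([0,\infty);L^2(M))$ which differ at arbitrarily small times. Both conserve mass, and their energy never exceeds that of $u_0$. For zero or spatially constant noise, \eqref{NLS} thus has neither pathwise uniqueness nor uniqueness in law.
\end{Theorem}

Let us outline the proofs. For Theorem~\ref{existence} we truncate the nonlinearity pointwise and leave the noise untouched, where \cite{H} uses spectral truncations. The noise then drops out of the potential energy, and no heat kernel bounds are needed. This truncation is classical in the deterministic theory \cite{C,Ha}.

Theorem~\ref{plane} is based on the estimate
\begin{equation}\label{strichartz}
\norm{e^{-\im tA}f}_{L^p(0,1;L^\infty(M))}\le C_p\norm f_{H^1},\qquad f\in H^1_0(M),\quad p<\infty,
\end{equation}
with $C_p$ independent of $M\subset\R^2$. A function in $H^1_0(M)$ can only be large at points near which the complement of $M$ has small capacity over many scales. Near such points waves disperse, since an obstacle of small capacity is a small perturbation of the free resolvent. We sum the resulting short-time estimates as in Burq, G\'erard and Tzvetkov \cite{BGT}.

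The domain in Theorem~\ref{counter} is a tower of shrinking rooms joined by tiny windows. Each storey contains two equal rooms and carries a state near a saddle point. When a storey leaves its saddle, it releases some mass into one room of the storey below and pushes that storey off its own saddle. The reaction times are summable. So there is one solution in which every storey stays near its saddle for a prescribed time, and another in which the storeys fall like dominoes, starting from the top of the tower. The proof uses resonant averaging (cf.\ \cite{KM}), generic non-resonance of eigenvalues (cf.\ \cite{PS}) and Wa\.zewski's shooting method. Non-uniqueness coming from infinitely small scales is known for dyadic fluid models \cite{FK,P}.

We now compare these results with the literature. On $\R^d$, the stochastic equation is well posed for all subcritical powers under noise assumptions close to \eqref{noise}, by Sauerbrey and van Winden \cite{SW}. Critical powers are treated by Zhang \cite{Z}. Pathwise uniqueness is known on compact surfaces \cite{BM}, on smooth bounded planar domains \cite{BFZ} and, for a range of powers, on compact three-manifolds \cite{BHW2}. Without noise, uniqueness on general planar domains was proved for $\alpha\le3$ by Vladimirov \cite{Vl} and Ogawa \cite{O}. Higher powers were accessible through Strichartz estimates on regular domains \cite{An} and polygons \cite{BFHM}. For general planar domains they are listed as an open problem in \cite[Remark 2.1]{Ha}, which Theorem~\ref{plane} solves. On $\R^d$ and $\mathbb T^d$, $d=3,4$, finite energy weak solutions are unique even for the defocusing critical power \cite{CHS}. The examples of non-uniqueness that we know of, such as Christ's \cite{Ch}, lie far below the energy space.

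Our results have the following limits. The domain in Theorem~\ref{counter} is not Lipschitz, and we do not show that the two solutions conserve energy. We do not decide whether a nondegenerate noise restores uniqueness there. We make no claim about uniqueness for Neumann conditions.

Section~\ref{setting} fixes the notion of solution. Sections~\ref{truncation} and~\ref{limit} prove Theorem~\ref{existence}, Section~\ref{planar} proves Theorem~\ref{plane}, and Section~\ref{tower} proves Theorem~\ref{counter}. Section~\ref{examples} discusses the hypotheses in examples.

\subsection*{Notational remarks}
\begin{itemize}
\item We write $H=L^2(M)$ and $\ip fg=\int f\bar g$. The norm of $L^p$ is $\norm\cdot_p$, and $\norm\cdot_{p\to q}$ is the operator norm from $L^p$ to $L^q$. The relation $a\lesssim b$ means $a\le Cb$.
\item Functions on open subsets of $\R^d$, and functions of the Dirichlet Laplacian, are extended by zero. We use freely that the Dirichlet heat kernel lies between $0$ and the free heat kernel.
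\end{itemize}

\section{The setting}\label{setting}

The space $V$ is separable and reflexive, and $V\subset H\subset V^*$ is a Gelfand triple. Put $\mu=-\frac12\sum_me_m^2$. By \eqref{noise} and the product rule,
\begin{equation}\label{multiplier}
\norm{\mu v}_{E_A}^2+\sum_m\norm{e_mv}_{E_A}^2\lesssim\norm v_{E_A}^2,\qquad v\in E_A.
\end{equation}

\begin{Definition}
A \emph{martingale solution} of \eqref{NLS} consists of a filtered probability space with the usual conditions, independent Brownian motions $\beta_m$ for this filtration, and an adapted process $u$ with weakly continuous paths in $V$, such that almost surely, for all $t\in[0,T]$,
\begin{equation}\label{ito}
u(t)=u_0+\int_0^t\big(-\im Au-\im F(u)+\mu u\big)\df s-\im\sum_m\int_0^te_mu\,\df\beta_m\qquad\text{in }V^*.
\end{equation}
\end{Definition}

If $E_A\subset L^{\alpha+1}$, then $V=E_A$ and this is the notion used in \cite{H}.

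\begin{Lemma}\label{mass}
Solutions have continuous paths in $H$ and constant mass. Two solutions $u,v$ with the same data and the same Brownian motions satisfy
\[
\norm{u(t)-v(t)}_2^2=2\int_0^t\Imag\ip{F(u)-F(v)}{u-v}\,\df s.
\]
\end{Lemma}

\begin{proof}
Stop the processes when their $V$-norm exceeds a given level. The It\^o formula in Gelfand triples \cite[Theorem 4.2.5]{LR} gives continuity in $H$ and applies to $\norm w_2^2$ for $w=u$ and $w=u-v$. We have $\Real\ip{\im Aw}w=\Real\ip{\im e_mw}w=0$ and $2\ip{\mu w}w+\sum_m\norm{e_mw}_2^2=0$. Only the nonlinear term remains, and it vanishes for $w=u$.
\end{proof}

\section{Uniform estimates for a truncated equation}\label{truncation}

Take a smooth concave function $\vartheta$ on $[0,\infty)$ which equals $r$ on $[0,1]$ and is constant on $[2,\infty)$. For $N>0$ put
\[
f_N(r)=\big(N\vartheta(r/N)\big)^{\alpha-1},\qquad F_N(z)=\lambda f_N(|z|)z,\qquad G_N(z)=\int_0^{|z|}f_N(r)r\,\df r.
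\]
Then $F_N$ is $C^1$ with bounded derivative. Concavity gives $0\le rf_N'\le(\alpha-1)f_N$. Hence the real derivative $\lambda F_N'(z)$ is symmetric with eigenvalues in $[f_N(|z|),\alpha f_N(|z|)]$, and
\begin{equation}\label{FN}
f_N(r)\le r^{\alpha-1},\qquad |F_N(z)|^{\frac{\alpha+1}\alpha}\le f_N(|z|)|z|^2\le(\alpha+1)G_N(z)\le|z|^{\alpha+1}.
\end{equation}
The truncated energy is $\mathcal E_N(v)=\frac12\norm{\nabla v}_2^2+\lambda\int G_N(v)$.

\begin{Prop}\label{truncated}
For $u_0\in E_A$, equation \eqref{ito} with $F_N$ in place of $F$ has a unique solution $u_N\in L^q(\Omega;C([0,T];E_A))$, $2\le q<\infty$. It conserves mass, and
\begin{equation}\label{energy}
\df\mathcal E_N(u_N)=\frac12\sum_m\norm{u_N\nabla e_m}_2^2\,\df t+\sum_m\Imag\ip{u_N\nabla e_m}{\nabla u_N}\,\df\beta_m.
\end{equation}
\end{Prop}

\begin{proof}
\step1 The coefficients are Lipschitz on $H$. By \eqref{multiplier} and the chain rule, they are continuous and of linear growth on $E_A$. The Picard iterates for the mild equation therefore converge in $L^q(\Omega;C([0,T];H))$ and are bounded in $L^q(\Omega;C([0,T];E_A))$. The limit $u=u_N$ has bounded paths in $E_A$, and the mild formula shows that they are continuous in $E_A$. Mass is conserved as in Lemma~\ref{mass}.

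\step2 It\^o's formula for the $E_A$-valued process $e^{\im tA}u(t)$ shows that $\frac12\df\norm{\nabla u}_2^2$ equals the right-hand side of \eqref{energy} plus $\Imag\ip{\nabla F_N(u)}{\nabla u}\df t$. Here we used
$\norm{\nabla(e_mu)}_2^2-\Real\ip{\nabla(e_m^2u)}{\nabla u}=\norm{u\nabla e_m}_2^2$.

The function $G_N$ is $C^2$ with bounded second derivatives. So we may apply the scalar It\^o formula to $\lambda G_N((1+\eps A)^{-1}u)$ at almost every point of $M$, integrate, and let $\eps\to0$. Since $G_N$ is radial, $G_N'(z)[\im z]=0$ and $G_N''(z)[\im z,\im z]=G_N'(z)[z]$. Thus all noise terms cancel, and $\lambda\,\df\int G_N(u)=\Imag\ip{\nabla u}{\nabla F_N(u)}\df t$. Adding the two identities gives \eqref{energy}.
\end{proof}

\begin{Prop}\label{uniform}
Under the assumptions of Theorem~\ref{existence}, for all $q<\infty$,
\[
\sup_N\E\sup_{t\le T}\Big(\norm{u_N(t)}_{E_A}^2+\int G_N(u_N(t))\Big)^q<\infty.
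\]
\end{Prop}

\begin{proof}
Let $Y=C_0+\mathcal E_N(u_N)$. For a large $C_0$ independent of $N$, mass conservation gives $\norm{u_N}_{E_A}^2+\int G_N(u_N)\lesssim Y$. In case ii) this uses \eqref{GN} and \eqref{FN}. Moreover, $Y(0)$ is bounded in $N$. By \eqref{energy} and \eqref{noise}, the drift of $Y$ is at most $CY$ and its quadratic variation has density at most $CY^2$. The Burkholder--Davis--Gundy inequality and Gronwall's lemma give the claim.
\end{proof}

\section{Passing to the limit in the truncated equation}\label{limit}

\begin{proof}[Proof of Theorem~\ref{existence}]
\step1 By Proposition~\ref{uniform} and \eqref{FN}, $\E|\ip{u_N(t)-u_N(s)}\varphi|^4\le C_\varphi|t-s|^2$ for $\varphi\in V$. Balls of $E_A$ are compact in $L^2_{\rm loc}(M)$ by the interior Rellich theorem. On such a ball, countably many functionals $\ip\cdot\varphi$ generate the topology of $L^2_{\rm loc}$. By the theorems of Kolmogorov and Arzel\`a--Ascoli, the laws of $u_N$ are tight in the Polish space $C([0,T];L^2_{\rm loc}(M))$.

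By Skorohod's theorem we may assume, along a subsequence and on a new probability space, that $u_N$ and its Brownian motions $\beta^N_m$ converge almost surely to some $u$ and $\beta_m$. Weak lower semicontinuity and Fatou's lemma give $\E\sup_t\norm{u(t)}_V^q<\infty$. In particular, $u$ is weakly continuous in $V$.

\step2 Fix $\varphi\in V$ and put $g_{N,m}=\Real\ip{-\im e_mu_N}\varphi$ and
\[
\mathcal M_N(t)=\Real\Big\langle u_N(t)-u_0-\int_0^t\big(-\im Au_N-\im F_N(u_N)+\mu u_N\big)\df s,\ \varphi\Big\rangle.
\]
Define $g_m$ and $\mathcal M$ in the same way from $u$ and $F$. The functions $F_N(u_N)$ converge to $F(u)$ locally in measure and are bounded in $L^{(\alpha+1)/\alpha}(\Omega\times[0,T]\times M)$. By Vitali's theorem they converge in $L^1(\Omega\times[0,T]\times K)$ for compact $K\subset M$.

Approximate $\varphi$ in $L^2\cap L^{\alpha+1}$ by test functions, and $\nabla\varphi$ in $L^2$ by test vector fields. Using the uniform bounds, we obtain $\mathcal M_N(t)\to\mathcal M(t)$ in probability, and hence in every $L^q(\Omega)$. Since $u_N(t)\rightharpoonup u(t)$ in $H$ and $|g_{N,m}|\le\norm{u_0}_2\norm{e_m\varphi}_2$, we also have $(g_{N,m})_m\to(g_m)_m$ in $L^q(\Omega\times[0,T];\ell^2)$.

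\step3 We identify the limit as in \cite{BO}. The processes
\[
\mathcal M_N,\qquad\mathcal M_N^2-\sum_m\int_0^\cdot g_{N,m}^2\,\df s,\qquad\mathcal M_N\beta^N_m-\int_0^\cdot g_{N,m}\,\df s
\]
are martingales for the filtration generated by $(u_N,\beta^N)$. By Step 2, their limits are martingales for the augmented filtration of $(u,\beta)$. In the same way, the $\beta_m$ are independent Brownian motions for this filtration. It follows that $\mathcal M-\sum_m\int_0^\cdot g_m\df\beta_m$ has zero quadratic variation. As $V$ is separable, \eqref{ito} holds. Lemma~\ref{mass} gives the remaining assertions.
\end{proof}

\section{Pathwise uniqueness in planar domains}\label{planar}

In this section $M\subset\R^2$ is open, $A$ is the Dirichlet Laplacian, and no constant depends on $M$. The bound $\norm{(1+A)^{-1}}_{2\to\infty}\lesssim1$ and scaling give
\begin{equation}\label{bernstein}
\norm{m(4^{-k}A)}_{2\to\infty}\lesssim2^k\sup_{s\ge0}(1+s)|m(s)|.
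\end{equation}
Fix a real $\varphi\in C_c^\infty(\R)$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put $\psi(s)=\varphi(s)-\varphi(4s)$ for $s\ge0$, so that $\psi$ is supported in $[\frac14,2]$. We write $v_{\le k}=\varphi(4^{-k}A)v$ and $v_k=\psi(4^{-k}A)v$.

For compact $K\subset\R^2$, let $A_K$ be the Dirichlet Laplacian on $\R^2\setminus K$, and let $\capa K$ be the infimum of $\norm h_{H^1(\R^2)}^2$ over all $h$ with $h\ge1$ quasi-everywhere on $K$. We use three classical facts \cite{FOT}. Capacity is subadditive. Functions in $H^1_0(M)$ vanish quasi-everywhere outside $M$. The equilibrium potential $1-(1+A_K)^{-1}1$ has integral $\capa K$.

\begin{Lemma}\label{obstacle}
There is $\kappa_0>0$ such that $\capa K\le\kappa_0$ implies
\[
\norm{\psi^2(A_K)e^{-\im tA_K}}_{1\to\infty}\lesssim(1+|t|)^{-1/2},\qquad t\in\R.
\]
\end{Lemma}

\begin{proof}
\step1 Let $\kappa=\capa K\le1$ and $D=(1-\Delta)^{-1}-(1+A_K)^{-1}$. The kernel of $D$ is symmetric, nonnegative and dominated by that of $(1-\Delta)^{-1}$. Also $0\le D1\le1$ and $\int D1=\kappa$. Hence
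\[
\norm D_{\infty\to1}\le\kappa,\qquad\norm D_{\infty\to2}=\norm D_{2\to1}\le\kappa^{1/2},\qquad\norm D_{1\to2}\lesssim1,
\]
and interpolation gives $\norm D_{2\to2}\lesssim\kappa^{1/4}$. With $X=L^1\cap L^2$ and $X'=L^\infty+L^2$, we obtain $\norm D_{X'\to X}\lesssim\kappa^{1/4}$.

\step2 For $\frac18\le\Real z\le4$ and $0<\Imag z\le1$, put
\[
Y(z)=\big(1-(1+z)(1+A_K)^{-1}\big)^{-1}=1+(1+z)(A_K-z)^{-1},
\]
and define $Y_0(z)$ likewise with $-\Delta$. The free resolvent has the kernel $\frac\im4H_0^{(1)}(\sqrt z|x|)$. For $|x|\le1$, this kernel is $O(1+\log\frac1{|x|})$ and its $z$-derivative is $O(1)$. For $|x|\ge1$, they are $O(|x|^{-1/2})$ and $O(|x|^{1/2})$. So $Y_0$ is bounded and $\frac12$-H\"older continuous in $z$ with values in $\mathcal L(X,X')$. We have $(1+(1+z)Y_0D)Y=Y_0$. For small $\kappa$, the Neumann series in $\mathcal L(X')$ shows that $Y$ has the same two properties, uniformly in $K$.

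\step3 By Stone's formula, the spectral measure of $A_K$ associated with $f,g\in X$ has a density on $[\frac14,2]$ with $C^{1/2}$-norm at most $C\norm f_X\norm g_X$. The Fourier transform of a compactly supported $C^{1/2}$ function is $O((1+|t|)^{-1/2})$. We apply this to the density times $\psi^2(s)e^{2s}$, with $f=e^{-A_K}f_0$ and $g=e^{-A_K}g_0$. Since $e^{-A_K}$ maps $L^1$ boundedly to $X$, the lemma follows.
\end{proof}

For integers $k\ge L\ge1$, let $\Gamma_{k,L}$ be the union of those dyadic squares of side $2^{-k}$ whose centre $y$ satisfies
\[
\capa\big(2^k\,(\bar B(y,2^{L-k})\setminus M)\big)\le\kappa_0.
\]

\begin{Lemma}\label{local}
For $4<p<\infty$ and every interval $I$ of length $4^{-k}2^{L/2}$,
\[
\norm{\psi(4^{-k}A)e^{-\im tA}f}_{L^p(I;L^\infty(\Gamma_{k,L}))}\lesssim_p4^{-k/p}\,2^k\norm f_2.
\]
\end{Lemma}

\begin{proof}
We rescale so that the squares have side $1$. By the $TT^*$ argument and Young's inequality, it suffices to show
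\begin{equation}\label{dispersive}
\norm{\psi^2(A)e^{-\im tA}f}_\infty\lesssim(1+|t|)^{-1/2}\norm f_1,\qquad|t|\le2^{L/2},
\end{equation}
for $f$ supported in one of the selected squares. For $L<3$ this follows from \eqref{bernstein}. Let $L\ge3$, let $y$ be the centre of the square, and put $K=\bar B(y,2^L)\setminus M$.

Choose an even Schwartz function $b$ with $b>0$ on $[0,2]$ whose Fourier transform is supported in $[-\frac12,\frac12]$. We can write
\[
\psi^2(\xi^2)e^{-\im t\xi^2}=b(\xi)^2\int_\R m_t(s)\cos(s\xi)\,\df s,\qquad|m_t(s)|\lesssim(1+|t|)^3|s|^{-3}.
\]
Insert $\xi=\sqrt A$ and $\xi=\sqrt{A_K}$. By finite speed of propagation, the parts with $|s|\le2^{L-1}$ give the same result when applied to $f$. By \eqref{bernstein}, the remaining parts have norm $O(2^{3L/2-2L})=O((1+|t|)^{-1})$ from $L^1$ to $L^\infty$. So \eqref{dispersive} follows from Lemma~\ref{obstacle}.
\end{proof}

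The next lemma says that the embedding of $H^1_0$ into $L^\infty$ can only fail on the sets $\Gamma_{k,L}$.

\begin{Lemma}\label{sobolev}
For all $v\in H^1_0(M)$,
\[
\norm v_\infty\lesssim\norm v_{H^1}+\sum_{L\ge1}L^3\sup_{k\ge L}\norm{v_k}_{L^\infty(\Gamma_{k,L})}.
\]
\end{Lemma}

\begin{proof}
\step1 Let $\norm v_{H^1}=1$ and $h=|v|$. Fix $x\in M$, and let $h_k$ be the mean of $h$ over $B(x,2^{-k})$. Applying \eqref{bernstein} to $(\varphi(s)-e^{-s})s^{-1/2}$ gives $|v_{\le k}(x)|\le(e^{4^{-k}\Delta}h)(x)+C$. The heat kernel at time $4^{-k}$ and the normalized indicator of the ball differ by a function whose $\dot H^{-1}$-norm is finite and independent of $k$. Therefore
\begin{equation}\label{mean}
|v_{\le k}(x)|\le h_k+C.
\end{equation}
Call a pair $(k,L)$ \emph{quiet} if $1\le L\le k$ and
\[
\int_{2^{-k}\le|y-x|\le2^{L+4-k}}|\nabla h|^2\,\df y\le L^{-2}.
\]
For given $L$, each point lies in at most $L+5$ of these annuli. Thus $(k,L)$ fails to be quiet for at most $CL^3$ values of $k\ge1$. All pairs $(k,1)$ are quiet. Let $L(k)$ be the largest $L$ for which $(k,L)$ is quiet. Then $\#\{k:L(k)=L\}\lesssim L^3$.

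\step2 We claim that there is an absolute constant $H_0$ such that $x\in\Gamma_{k,L}$ whenever $(k,L)$ is quiet and $h_k\ge H_0$. Rescale by $2^k$, which preserves the Dirichlet integral. Cover $\bar B(x,2^L+1)$ by unit balls $B_i$ centred in it, such that the doubled balls $2B_i$ have bounded overlap. Let $\bar h_i$ be the mean of $h$ over $2B_i$.

If the centre of $B_i$ is within distance $6$ of $x$, Poincar\'e's inequality gives $|\bar h_i-h_k|\lesssim1$. Otherwise, join $2B_i$ to such a ball by a chain of $O(L)$ balls in the annulus, in which consecutive balls have comparable radii and overlap in a fixed proportion. To do so, first double the radius repeatedly and then move towards $x$. Each step changes the mean by $O(1/L)$, so again $|\bar h_i-h_k|\lesssim1$. Hence $\bar h_i\ge H_0/2$ if $H_0$ is large.

We use $1-h/\bar h_i$, multiplied by a cutoff in $2B_i$, as a test function for the capacity. Poincar\'e's inequality gives
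\[
\capa(\bar B_i\setminus M)\lesssim H_0^{-2}\int_{2B_i}|\nabla h|^2.
\]
By subadditivity, $\capa(\bar B(x,2^L+1)\setminus M)\lesssim H_0^{-2}$. This proves the claim.

\step3 We may assume $H_0>h_0$, since $h_0\lesssim1$. Given $n$, let $k_0$ be the largest $k\in[0,n]$ with $h_k<H_0$. By \eqref{mean},
\[
|v_{\le n}(x)|\le H_0+C+\sum_{k_0<k\le n}|v_k(x)|,
\]
and $x\in\Gamma_{k,L(k)}$ for every $k$ in the sum. Group the terms according to $L(k)$ and let $n\to\infty$.
\end{proof}

\begin{Prop}\label{stochstrich}
Let $w$ be a mild solution of $\df w=(-\im Aw+f)\df t+\sum_mg_m\df\beta_m$ with values in $H^1_0(M)$. Assume that almost surely
\[
\norm{w(t)}_{H^1}^2+\norm{f(t)}_2^2+\sum_m\norm{g_m(t)}_{H^1_0}^2\le1,\qquad t\ge0.
\]
Then $\E\int_0^T\norm{w(t)}_\infty^p\,\df t\le C_{p,T}$ for all $p<\infty$. In particular, \eqref{strichartz} holds.
\end{Prop}

\begin{proof}
We may take $p>4$. Extend $w$ to negative times by the free flow. Let $c_k(s)$ be $2^k$ times the $L^2$-norm of the part of $w(s)$ with spectrum in $[4^{k-1},2\cdot4^k]$. Then $\sum_kc_k(s)^p\lesssim1$.

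Let $k\ge L$ and $\tau=4^{-k}2^{L/2}\le2^{-3k/2}$. For $t\in[s,s+\tau]$, write $w_k(t)=e^{-\im(t-s)A}w_k(s)+r(t)$. By \eqref{bernstein} and the Burkholder--Davis--Gundy inequality in $H^1_0$,
\[
\big(\E\norm{r(t)}_\infty^p\big)^{1/p}\lesssim2^k\tau+\tau^{1/2}\lesssim2^{-k/2}.
\]
Lemma~\ref{local} therefore gives
\[
\E\int_s^{s+\tau}\norm{w_k(t)}_{L^\infty(\Gamma_{k,L})}^p\,\df t\lesssim4^{-k}\,\E c_k(s)^p+\tau2^{-kp/2}.
\]
Integrate over $s\in[-1,T]$, divide by $\tau$ and sum over $k\ge L$. This yields
\[
\E\int_0^T\sup_{k\ge L}\norm{w_k(t)}_{L^\infty(\Gamma_{k,L})}^p\,\df t\lesssim_T2^{-L/2}.
\]
Since $\sum_LL^32^{-L/(2p)}<\infty$, Lemma~\ref{sobolev} and Minkowski's inequality finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{plane}]
Let $u$ be a solution. Switch off the nonlinearity and the noise terms at the first time at which $\norm u_{H^1}$ exceeds a given large level, or at time $T$ if this comes first. The resulting process is a multiple of one covered by Proposition~\ref{stochstrich}, because of \eqref{multiplier} and $H^1_0\subset L^{2\alpha}$. Hence $u\in L^p(0,T;L^\infty)$ almost surely. Then $F(u)\in L^1(0,T;H^1_0)$, and the mild formula shows that $u$ is continuous in $H^1_0$. For two solutions, Lemma~\ref{mass} gives
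\[
\norm{u(t)-v(t)}_2^2\lesssim\int_0^t\big(\norm u_\infty+\norm v_\infty\big)^{\alpha-1}\norm{u-v}_2^2\,\df s,
\]
so $u=v$ by Gronwall's lemma. The last assertion follows from Theorem~\ref{existence} and the Yamada--Watanabe theorem \cite{Ku}.
\end{proof}

\section{A domain without uniqueness}\label{tower}

We fix $d$, $\alpha$ and $\lambda$ as in Theorem~\ref{counter} and take $e_m=0$. A star denotes reflection in $\{x_1=0\}$, the direction $x_d$ is vertical, and $\partial_n$ is the inward normal derivative. For a number $R>1$ to be chosen, put
\[
\varrho=R^{-1/2},\qquad\am=\big(\tfrac12R^{(d-2)/2}\big)^{1/2},\qquad\Lambda=\am^{\alpha-1},\qquad\eps=\Lambda/R,\qquad\gamma=\tfrac12-\tfrac d2\big(\tfrac12-\tfrac1{\alpha+1}\big).
\]
Since $\alpha$ is subcritical, $\eps<1$ and $\gamma>0$. Storey $k$ will have size $\varrho^k$, amplitude $\am^k$, energy of order $2^{-k}$ and reaction time of order $\Lambda^{-k}$.

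\subsection{The rooms}

\begin{Lemma}\label{room}
There are a box $Q=\prod_i(0,l_i)$ and a domain $B$, obtained by removing a closed ball from $Q$, with the following properties. Let $\phi>0$ be its Dirichlet ground state, with eigenvalue $\nu$. There is a real eigenfunction $\chi$, with eigenvalue $R\nu$, such that:
\begin{itemize}
\item[a)] The eigenvalues of $B$, listed with multiplicity, are linearly independent over $\mathbb Q$, and $R^2\nu$ is not among them.
\item[b)] $\Lambda\ge8$ and $\Lambda^\gamma>2$.
\item[c)] $\partial_n\chi(p_0)=0$ at some point $p_0$ of the open face $\{x_1=0\}$.
\item[d)] A map $Sx=q+\varrho x$ sends the closed bottom faces of $B$ and $B^*$ into the open top face of $B$, and $\partial_n\chi(Sp_1)=\lambda\,\partial_n\chi(Sp_1^*)\ne0$ for some $p_1$ in the open bottom face of $B$.
\end{itemize}
\end{Lemma}

\begin{proof}
\step1 Take the numbers $l_i^{-2}$ algebraically independent. Then the eigenvalues $\nu_{\mathbf k}=\pi^2\sum_ik_i^2l_i^{-2}$ of $Q$ are simple. The squares $\phi_{\mathbf k}^2$ of the normalized eigenfunctions, which are multiples of $\prod_i\sin^2(k_i\pi x_i/l_i)$, are linearly independent analytic functions. So there is $x_0\in Q$ at which their values are linearly independent over $\mathbb Q$. Let $B_r=Q\setminus\bar B(x_0,r)$ for small $r>0$.

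By analytic perturbation theory \cite[Chapter VII]{K}, the eigenvalues of $B_r$ are given by countably many real-analytic functions of $r$. They are nondecreasing by domain monotonicity. As $r\to0$ they converge to the distinct numbers $\nu_{\mathbf k}$, so we may label them $\nu_{\mathbf k}(r)$. The classical formula for a small hole reads
\[
\nu_{\mathbf k}(r)=\nu_{\mathbf k}+C_d\,r^{d-2}\phi_{\mathbf k}(x_0)^2+o(r^{d-2}),\qquad C_d>0;
\]
see \cite[Theorem 1.4]{AFHL}, where the leading term is written as a capacity. Hence no nontrivial rational relation among the $\nu_{\mathbf k}(r)$ holds identically.

Let $\mathbf 1=(1,\dots,1)$ and $\mathbf n=(m,2,1,\dots,1)$. No relation $\nu_{\mathbf n}(r)^2=\nu_{\mathbf 1}(r)\nu_{\mathbf k}(r)$ holds identically either. Indeed, at $r=0$ it would be a polynomial identity in the $l_i^{-2}$, which contradicts unique factorization. With $R=\nu_{\mathbf n}(r)/\nu_{\mathbf 1}(r)$, property a) thus holds for all but countably many small $r$.

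\step2 Take $m$ large and first let $r=0$. Then b) holds with room to spare, and $\varrho$ is of order $1/m$. The function $\partial_n\phi_{\mathbf n}$ changes sign on the face $\{x_1=0\}$. Choose $q_1$ near $l_1/2$, $q_i=l_i/4$ for $1<i<d$, and $q_d=l_d$. Choose $p_1$ so that $t_0=m\pi\varrho(p_1)_1/l_1$ lies in $(0,\pi/2)$. With $t=m\pi q_1/l_1$, the two normal derivatives in d) are the same nonzero multiple of $\sin(t+t_0)$ and $\sin(t-t_0)$. The function $\sin(t+t_0)-\lambda\sin(t-t_0)$ changes sign at points where neither term vanishes.

As $r\to0$, the eigenfunction $\chi$ for $\nu_{\mathbf n}(r)$ converges to $\phi_{\mathbf n}$ in $C^1$ near the faces, by odd reflection. So c) and d) hold for small $r$ by the intermediate value theorem.
\end{proof}

We move the origin to the fixed point of $S$, keeping the meaning of the star. Then $Sx=\varrho x$. The \emph{rooms} are the pairwise disjoint sets
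\[
S^kB,\qquad S^kB^*,\qquad S^k\big((SB)^*\big),\qquad k\in\Z.
\]
The first two form storey $k$, and storey $k+1$ stands on $S^kB$. The third is a closet standing on $S^kB^*$, which only serves as a counterweight. Let $M_\infty$ be the union of all rooms and $A_\infty$ its Dirichlet Laplacian, which is the direct sum of those of the rooms.

Normalize $\phi$ by $\int\phi^{\alpha+1}=\frac2{\alpha-1}\int\phi^2$. Let $\psi^1=\phi$ on $B$, let $\psi^2=-\lambda\phi^*$ on $B^*$, and let $\psi^3$ be a real multiple of $\chi\circ S$ on $S^{-1}B$ with $\norm{\psi^3}_2=\norm\phi_2$. These are eigenfunctions of $A_\infty$ with eigenvalue $\nu$. The \emph{main modes} are
\[
\psi^i_k=\am^k\,\psi^i\circ S^{-k},\qquad k\in\Z,\quad i=1,2,3.
\]
They have eigenvalue $\nu R^k$ and satisfy $\norm{\nabla\psi^i_k}_2^2=2^{-k}E_0$, where $E_0=\nu\norm\phi_2^2$.

\subsection{The windows}

For a point $p$ on a flat wall, let $\ell_p(h)$ be the sum of the inward normal derivatives of $h$ at $p$ from the two sides.

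\begin{Lemma}\label{window}
Let $\mathcal B$ be a ball centred at a point $p$ of a hyperplane $\Sigma$. Let $D_j\subset\Sigma$ be discs with centre $p$ and radii $\rho_j\to0$. Suppose that $h_j\in H^1(\mathcal B)$ vanishes on $\Sigma\setminus D_j$, that $|h_j|+|\Delta h_j|\le C$ in $\mathcal B_j=\mathcal B\setminus(\Sigma\setminus D_j)$, and that $h_j\rightharpoonup h$ in $L^2(\mathcal B)$. Then for every continuous $g$,
\[
\rho_j^{-d}\int_{D_j}g\,h_j\to c_d\,g(p)\,\ell_p(h),
\]
where $c_d>0$ depends only on $d$. The left-hand side is bounded in terms of $C$, $\mathcal B$ and $\sup|g|$.
\end{Lemma}

\begin{proof}
Let $w_j\in H^1_0(\mathcal B_j)$ solve $-\Delta w_j=\delta_{D_j}$, where $\delta_{D_j}$ is surface measure on $D_j$. Then $w_j\ge0$ and
\[
\int_{D_j}w_j=\norm{\nabla w_j}_2^2=\sup_{w\in H^1_0(\mathcal B_j)}\Big(2\int_{D_j}w-\norm{\nabla w}_2^2\Big),
\]
with $w$ real-valued. After scaling $D_j$ to the unit disc, the supremum increases with the radius of the ball, and it is bounded by the trace and Sobolev inequalities. Hence $\rho_j^{-d}\int_{D_j}w_j$ converges to some $c_d\in(0,\infty)$.

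In each half-ball, let $h_j^0$ solve $\Delta h_j^0=\Delta h_j$, with $h_j^0=0$ on the flat part of the boundary and $h_j^0=h_j$ on the spherical part. By odd reflection, $h_j^0$ is bounded in $C^{1,1/2}$ near $p$ on either side. The function $v_j=h_j-h_j^0\in H^1_0(\mathcal B_j)$ solves $-\Delta v_j=g_j\delta_{D_j}$, where $g_j(x)=\ell_x(h_j^0)$ is bounded. So $\norm{\nabla v_j}_2^2\lesssim\rho_j^d\to0$. Consequently, $h_j^0\to h$ in $C^1$ near $p$ on either side, and $\sup_{D_j}|g_j-\ell_p(h)|\to0$. The maximum principle now gives $|v_j|\lesssim w_j$ and $v_j=(\ell_p(h)+o(1))w_j$. Finally, $h_j=v_j$ on $D_j$.
\end{proof}

Put $p_2=(Sp_1)^*$. The windows will be centred at the points $S^kp_0$, $S^kp_1$, $S^kp_1^*$ and $S^kp_2$. They connect, in this order, the two rooms of storey $k$, each of these rooms to $S^{k-1}B$, and $S^kB^*$ to its closet. Give these points the weights $s(p)=s_i\varrho^{kd}\eps^k$ with $i=0,1,1,2$, respectively. Define
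\[
\qf(h,\psi)=-\sum_ps(p)\,\ell_p(h)\,\ell_p(\psi).
\]
For a parameter $\sigma\in(0,1)$ we choose $s_0,s_1,s_2>0$ such that
\begin{equation}\label{coupling}
\qf(\psi^1,\psi^2)=\tfrac\lambda2\norm\phi_2^2,\qquad\qf(\psi^1,\psi^3)=-\qf(\psi^2,\psi^3)=\sigma\norm\phi_2^2,\qquad\qf(\psi^1,\psi^1)=\qf(\psi^2,\psi^2).
\end{equation}
This is possible because $\partial_n\phi>0$ on the open faces. The first condition determines $s_0$. By Lemma~\ref{room}\,d), the second holds for a suitable $s_1$ and a suitable sign of $\psi^3$. The third reads
\[
s_2\,\partial_n\phi(Sp_1)^2=s_1\varrho^d\eps\big(\partial_n\phi(Sp_1)^2+\partial_n\phi(Sp_1^*)^2\big).
\]
Note that $s_0$ does not depend on $\sigma$, while $s_1$ and $s_2$ are proportional to $\sigma$.

The \emph{window} at $p$ is the open disc in the wall with radius $(s(p)/c_d)^{1/d}$. Let $M$ be the union of all rooms with $k\ge k_*$ and all windows between them. Here $k_*$ is so large that these windows are disjoint and lie inside the faces they connect. Then $M$ is a bounded domain.

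Let $A_j$ be the Dirichlet Laplacian of $S^{-j}M$. In $S^{-j}M$, the window at a fixed point $p$ has radius $(\eps^js(p)/c_d)^{1/d}$, which tends to $0$. So weak limits of bounded sequences from $H^1_0(S^{-j}M)$ lie in $H^1_0(M_\infty)$. Conversely, each element of $C_c^\infty(M_\infty)$ lies in $H^1_0(S^{-j}M)$ for large $j$. This implies strong resolvent convergence, and hence
\begin{equation}\label{mosco}
m(A_j)f\to m(A_\infty)f\quad\text{in }L^2
\end{equation}
for $f\in L^2(M_\infty)$ and bounded $m$ whose discontinuities are finitely many positive numbers that are not eigenvalues of $A_\infty$. By the Gaussian bound, $e^{-A_j}f\to e^{-A_\infty}f$ also in $L^q$, $1\le q<\infty$, if $f$ is bounded and supported in one room.

Fix $\theta\in(\nu/R,\nu)$ such that no $\theta R^k$ is an eigenvalue of $A_\infty$. In the rest of this section, $P_k$ is the spectral projection onto $(\theta R^k,\theta R^{k+1}]$ for the Laplacian of the domain at hand. We write $u_k=P_ku$, $u_{<k}=\sum_{l<k}P_lu$ and $u_{\ge k}=u-u_{<k}$.

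\subsection{The averaged equation}

For $a,b\in\mathbb C$ put
\[
v=\tfrac12(a+b),\qquad w=\tfrac12(a-b),\qquad\zeta(a,b)=w\bar v,\qquad x=\Real\zeta-\lambda\Imag\zeta,\qquad y=\Real\zeta+\lambda\Imag\zeta.
\]
The function $\zeta$ does not change if $a$ and $b$ are multiplied by a common phase. For $|\xi|\le\frac12$, let $(a^0(\xi),b^0(\xi))$ be the pair with $v\ge|w|$, $v^2+|w|^2=1$, $x=\xi$ and $y=0$. It depends continuously on $\xi$.

Given $n\ge J>k_*$ and $\xi=(\xi_J,\dots,\xi_n)\in[-\frac12,\frac12]^{n-J+1}$, let $u=u^{n,\xi}$ be the solution of the truncated equation
\begin{equation}\label{data}
\im\partial_tu=Au+F_N(u),\qquad N=n\am^n,\qquad u(0)=\sum_{k=J}^nP_k\big(a^0(\xi_k)\psi^1_k+b^0(\xi_k)\psi^2_k\big).
\end{equation}
It depends continuously on $\xi$ in $L^2$, locally uniformly in time. We have $\norm{\nabla u_k(0)}_2^2\le2E_02^{-k}$. By energy conservation, the Sobolev inequality and continuity in time,
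\begin{equation}\label{global}
\sup_{t\ge0}\norm{\nabla u(t)}_2^2\le5E_02^{-J}
\end{equation}
if $J$ is large. We observe storey $j$ on its own time scale through
\[
\zeta_j(\Lambda^jt)=\norm{\psi_j^1}_2^{-4}\,\zeta\big(\ip{u(t)}{\psi^1_j},\ip{u(t)}{\psi^2_j}\big).
\]

To describe the limiting dynamics, define the real function $g$ by
\[
g(r,s)\,r\norm\phi_2^2=\frac\lambda{2\pi}\int_0^{2\pi}\ip{F(r\phi+se^{\im t}\psi^3_1)}\phi\,\df t,\qquad r>0,\quad s\ge0.
\]
The right-hand side is locally Lipschitz and vanishes at $r=0$, so $g$ is bounded on bounded sets. Also $g(r,0)=\frac2{\alpha-1}r^{\alpha-1}$. The mean of $|1+z|^{\alpha-1}(1+z)$ over $|z|=t$ equals $1+\frac{\alpha^2-1}4t^2+o(t^2)$, and it differs from $1$ by at most $Ct^2(1+t)^{(\alpha-3)_+}$. Dominated convergence therefore gives
\begin{equation}\label{positive}
\lim_{(r,s)\to(1,0)}\frac{g(r,s)-g(r,0)}{s^2}=\frac{\alpha^2-1}{4\norm\phi_2^2}\int_B\phi^{\alpha-1}(\psi^3_1)^2>0.
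\end{equation}

A \emph{chain} on $[0,T]$ is a family of Lipschitz functions $(a_k,b_k,c_k)$ on $[0,\Lambda^kT]$, $k\in\Z$, with
\begin{equation}\label{chain}
\begin{aligned}
\im\dot a_k&=\lambda\big(g(|a_k|,|c_{k+1}(\Lambda t)|)\,a_k+\tfrac12b_k\big)+\kappa a_k+\sigma c_k,\\
\im\dot b_k&=\lambda\big(g(|b_k|,0)\,b_k+\tfrac12a_k\big)+\kappa b_k-\sigma c_k,\\
\im\dot c_k&=\kappa_k(t)\,c_k+\sigma(a_k-b_k).
\end{aligned}
\end{equation}
Here $\kappa$ and $\kappa_k(t)$ are real and bounded by a fixed constant which does not depend on $\sigma$. We require that $c_k(0)=0$, and that $(a_k,b_k)(0)$ is either zero (storey $k$ is \emph{empty}) or of the form $(a^0(\xi'),b^0(\xi'))$. The quantity $m_k=|a_k|^2+|b_k|^2+|c_k|^2\in\{0,2\}$ is conserved.

\begin{Prop}\label{averaging}
Let $\sigma$, $T$ and $\eta>0$ be given. If $J$ is large enough, the following holds for all $n\ge J$, all $\xi$ and all $j\in[J,n]$.
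\begin{itemize}
\item[a)] $\norm{\nabla u_{\ge j}(t)}_2^2\le5E_02^{-j}$ for $0\le t\le T\Lambda^{-j}$.
\item[b)] There is a chain on $[0,T]$ whose storey $0$ has initial parameter $\xi'$ with $|\xi'-\xi_j|\le\eta$, such that $|\zeta_j-\zeta(a_0,b_0)|\le\eta$ on $[0,T]$. If $j=n$, its storey $1$ is empty. If $j<n$, it is not empty and $|\zeta_{j+1}-\zeta(a_1,b_1)|\le\eta$ on $[0,\Lambda T]$.
\end{itemize}
\end{Prop}

\begin{proof}
Suppose that there is a sequence of counterexamples with $J\to\infty$. In each of them, let $j$ be the first index at which a) or b) fails. All limits below are taken along this sequence, and we pass to subsequences freely. Put
\[
U(t,x)=\am^{-j}u(\Lambda^{-j}t,\varrho^jx),\qquad0\le t\le T.
\]
Then $\im\partial_tU=\eps^{-j}A_jU+\tilde F(U)$, where $\tilde F=F_{N\am^{-j}}$ and $N\am^{-j}\to\infty$. Moreover, $\norm{\nabla U}_2^2=2^j\norm{\nabla u}_2^2$. We may assume that, for each $l\in\Z$, either $j+l\notin[J,n]$ eventually, or $\xi_{j+l}$ converges. We put $m_l=0$ in the first case and $m_l=2$ in the second, and $\Sigma_k=E_0\sum_{l\ge k}m_l2^{-l}$.

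By \eqref{global} and the minimality of $j$, we have $\norm{\nabla U_{\ge k}(t)}_2^2\lesssim2^{-k}$ for $k\le0$. For $k=0$ this follows from the case $k=-1$. The Gaussian bound gives $\norm{P_k}_{2\to\infty}\lesssim R^{kd/4}$. Summing geometric series, we obtain for $k\le0$
\begin{equation}\label{envelope}
\begin{aligned}
\norm{U_{<k}}_\infty&\lesssim\am^k,&\norm{A_jU_{<k}}_\infty&\lesssim(R\am)^k,\\
\norm{A_jU_{<k}}_2^2&\lesssim(R/2)^k,&\qquad\norm{U_{\ge k}}_2^2&\lesssim(2R)^{-k}.
\end{aligned}
\end{equation}

\step1 We show that for each fixed $k\le0$, uniformly in $t\le T$,
\begin{equation}\label{flux}
\norm{\nabla U_{\ge k}(t)}_2^2\le\Sigma_k+C(\Lambda/2)^k+o(1),
\end{equation}
with $C$ independent of $k$. We have $\frac{\df}{\df t}\norm{\nabla U_{<k}}_2^2=2\Imag\ip{\tilde F(U)}{A_jU_{<k}}$ and
\[
|\tilde F(U)-\tilde F(U_{<k})|\lesssim\Lambda^k|U_{\ge k}|+|U_{\ge k}|^\alpha.
\]
By \eqref{envelope} and the H\"older and Sobolev inequalities,
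\begin{equation}\label{high}
|\ip{\tilde F(U)-\tilde F(U_{<k})}{A_jU_{<k}}|\lesssim(\Lambda/2)^k.
\end{equation}
Indeed, for $k=0$ the norms of $U_{\ge0}$ and $A_jU_{<0}$ in $L^2\cap L^{\alpha+1}$ are bounded, and the general case follows by scaling.

Next, let $\mathcal D_k=\lambda\Real\ip{\nabla\tilde F(U_{<k})}{\nabla U_{<k}}$. The eigenvalue bounds for $\lambda F_N'$ from Section~\ref{truncation} give
\[
|\ip{\tilde F(U_{<k})}{A_jU_{<k}}|\le\alpha\mathcal D_k,\qquad\norm{\nabla\tilde F(U_{<k})}_2^2\lesssim\Lambda^k\mathcal D_k.
\]
For $k<0$ we therefore have
\begin{align*}
\mathcal D_{k+1}-\mathcal D_k&=\lambda\Real\ip{\tilde F(U_{<k+1})-\tilde F(U_{<k})}{A_jU_{<k+1}}+\lambda\Real\ip{\nabla\tilde F(U_{<k})}{\nabla U_k}\\
&\le C(\Lambda/2)^k+C\big((\Lambda/2)^k\mathcal D_k\big)^{1/2}.
\end{align*}
So $\mathcal D_{k+1}\le2\mathcal D_k+C(\Lambda/2)^k$. As $\mathcal D_k=0$ for very negative $k$ and $\Lambda/2>2$, this yields $\mathcal D_k\lesssim(\Lambda/2)^k$. Together with \eqref{high}, it shows that $\norm{\nabla U_{<k}}_2^2$ changes by at most $C(\Lambda/2)^k$ on $[0,T]$.

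Finally, $u$ is bounded in $H^1_0$ and Lipschitz in $H^{-1}$, so $\norm{u(t)-u(0)}_{\alpha+1}\lesssim t^\gamma$. Up to time $T\Lambda^{-j}$, its potential energy thus changes by $O(\Lambda^{-\gamma j})=o(2^{-j})$. By energy conservation, $\norm{\nabla U}_2^2$ changes by $o(1)$. Since $\norm{\nabla U_{\ge k}(0)}_2^2\le\Sigma_k+o(1)$, we obtain \eqref{flux}.

\step2 We extract the slow variables. By \eqref{envelope} with $k=0$, the function $U(t)$ is bounded in $L^\infty+L^2$, and $\tilde F(U(t))$ is bounded in $L^\infty+L^{(\alpha+1)/\alpha}$. Caccioppoli's inequality for $U_{<0}$ shows that $U(t)$ is bounded in $H^1$ of each room. Hence it is relatively compact in $L^{\alpha+1}$ of each room. Moreover, $e^{-A_j}U(t)$ and $A_je^{-A_j}U(t)$ are bounded in $L^\infty$. All this is uniform in $t$.

Let $\psi$ run through an orthonormal basis of real eigenfunctions of the rooms, and let $\omega$ denote the eigenvalue of $\psi$. Put
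\[
z_\psi^j(t)=e^{\im\omega t\eps^{-j}}\ip{U(t)}{e^{\omega-A_j}\psi}.
\]
Green's formula in the room of $\psi$ gives
\begin{equation}\label{slow}
\im\dot z^j_\psi=e^{\im\omega t\eps^{-j}}\Big(-\eps^{-j}\sum_D\int_D\partial_n\psi\;e^{\omega-A_j}U+\ip{\tilde F(U)}{e^{\omega-A_j}\psi}\Big),
\end{equation}
where $D$ runs through the finitely many windows of that room. By Lemma~\ref{window}, the right-hand side is bounded. So we may assume that each $z_\psi^j$ converges uniformly to a Lipschitz function $z_\psi$. Put $Z(t)=\sum_\psi z_\psi(t)\psi$. On each room, $Z$ is bounded in $H^1_0$ and continuous in $L^{\alpha+1}$, and by compactness
\begin{equation}\label{profile}
U(t)-e^{-\im t\eps^{-j}A_\infty}Z(t)\to0\quad\text{in $L^{\alpha+1}$, uniformly in $t$.}
\end{equation}
By \eqref{mosco} and \eqref{envelope}, $Z(0)=\sum_l(a^0\psi^1_l+b^0\psi^2_l)$, where the sum runs over the $l$ with $m_l=2$, and $a^0,b^0$ are evaluated at $\lim\xi_{j+l}$.

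\step3 We average. Suppose that $t_j\in[0,T]$ and $U(t_j)\to W$ in each room. Then $e^{-A_j}U(t_j)\rightharpoonup e^{-A_\infty}W$ in each room, because $e^{-A_j}f\to e^{-A_\infty}f$ in $L^1\cap L^2$ for bounded $f$ supported in a room. By Lemma~\ref{window}, the bracket in \eqref{slow} at time $t_j$ converges to
\[
\Phi_\psi(W)=\qf(e^{\omega-A_\infty}W,\psi)+\ip{F(W)}\psi.
\]
In view of \eqref{profile}, the bracket equals $\Phi_\psi(e^{-\im t\eps^{-j}A_\infty}Z(t))+o(1)$, uniformly in $t$. The function $s\mapsto e^{\im\omega s}\Phi_\psi(e^{-\im sA_\infty}W)$ is almost periodic, and it depends continuously on $W$, uniformly in $s$. Approximating $Z$ by step functions in $t$, we find that $\im\dot z_\psi(t)$ is the mean value of this function for $W=Z(t)$.

By Lemma~\ref{room}\,a) and Weyl's equidistribution theorem, the result is
\begin{equation}\label{averaged}
\im\dot z_\psi=\qf(\Pi_\omega Z,\psi)+\E\Big[e^{\im\vartheta_\psi}\Big\langle F\Big(\sum_{\psi'}e^{-\im\vartheta_{\psi'}}z_{\psi'}\psi'\Big),\psi\Big\rangle\Big].
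\end{equation}
Here $\Pi_\omega$ is the eigenprojection of $A_\infty$, the sum runs over the basis of the room of $\psi$, and the $\vartheta_{\psi'}$ are independent uniformly distributed phases. The last term is a real multiple of $z_\psi$. To see this, absorb the arguments of the $z_{\psi'}$ into the phases and then replace all phases by their negatives. If $z_\psi=0$, the term vanishes on integrating over $\vartheta_\psi$.

For $\psi=\psi^1,\psi^2,\psi^3$, up to normalization, the first term in \eqref{averaged} involves only these three modes. Indeed, their other neighbours are $SB$, $SB^*$, $(SB)^*$, $S^{-2}B$ and $S^{-1}B^*$. The first three do not have the eigenvalue $\nu$ because they are too small, and the fourth does not have it by Lemma~\ref{room}\,a). The window to $S^{-1}B^*$ does not act on $\psi^3$ by Lemma~\ref{room}\,c). The same holds for every storey by scaling.

Let $a_k(\Lambda^kt)$, $b_k(\Lambda^kt)$ and $c_k(\Lambda^kt)$ be the coefficients of $\psi^1_k$, $\psi^2_k$ and $\psi^3_k$ in $Z(t)$. Since $\qf$ is real and symmetric, we conclude that
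\begin{equation}\label{conserved}
|a_k|^2+|b_k|^2+|c_k|^2=m_k\quad\text{at all times.}
\end{equation}

\step4 We show that no other mode is excited. Let $t_j\to t$ and $U(t_j)\to W$ in each room. By \eqref{profile}, the coefficients of $W$ have the same moduli as those of $Z(t)$. For $k\le0$, we have $U_{\ge k}(t_j)\rightharpoonup W_{\ge k}$ in $H^1(\R^d)$. This follows from \eqref{mosco}: write $U=U_{<k'}+U_{\ge k'}$ with $k'$ very negative, and note that the first part is $O(\am^{k'})$ in $L^\infty$, while the second is bounded in $L^2$.

By \eqref{flux}, $\norm{\nabla W_{\ge k}}_2^2\le\Sigma_k+C(\Lambda/2)^k$. By \eqref{conserved}, the main modes alone contribute $\Sigma_k$. Letting $k\to-\infty$, we see that $Z(t)$ consists of main modes only. Moreover, weak lower semicontinuity for $U_{\ge k}-U_{\ge0}$ and \eqref{flux} give
\[
\limsup\norm{\nabla U_{\ge0}(t_j)}_2^2\le\Sigma_k+C(\Lambda/2)^k-(\Sigma_k-\Sigma_0).
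\]
As $k\to-\infty$, the right-hand side tends to $\Sigma_0\le4E_0$. Hence a) holds at the index $j$ eventually.

Since $Z$ consists of main modes, \eqref{averaged} and \eqref{coupling} reduce to \eqref{chain}. The nonlinear contribution to $\kappa_k$ is bounded for the same reason as $g$. By \eqref{profile} and the phase invariance of $\zeta$, assertion b) also holds eventually. This contradicts the choice of $j$.
\end{proof}

\subsection{The two solutions}

We now fix the remaining parameters: first a small $\delta>0$, and then a small $\sigma$. The constants below do not depend on $\sigma$. Put
\[
\tau=8\log(1/\sigma),\qquad T=\Lambda\tau,\qquad\eta=\sigma^4,\qquad\eta_0=\sigma^{1.8},
\]
and take $J$ as in Proposition~\ref{averaging}.

Consider a chain whose storey $0$ is not empty. We omit the index $0$ and write $\rho(t)=\sup_{s\le t}|\zeta(s)|$ and $c^+(t)=c_1(\Lambda t)$. The last equation in \eqref{chain} gives
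\begin{equation}\label{probe}
|c_k(t)|\le\sigma\int_0^t|a_k-b_k|\,\df s\le2\sigma t.
\end{equation}
As long as $\rho(t)\le2\delta$, continuity shows that $|a|$, $|b|$ and $|v|$ are close to $1$ and that $|w|\le2|\zeta|$. Thus $|c(t)|\le4\sigma T\rho(t)$. From \eqref{chain} we compute
\[
\im\dot\zeta=\lambda\Big(-\zeta+\tfrac12\big(g(|a|,|c^+|)-g(|b|,0)\big)\big(|v|^2-|w|^2\big)\Big)+\sigma c\bar v.
\]
We have $|a|^2=1-\frac12|c|^2+2\Real\zeta$ and $|b|^2=1-\frac12|c|^2-2\Real\zeta$. Hence $\frac12(g(|a|,0)-g(|b|,0))$ equals $2\Real\zeta$ up to an error $O(|\zeta|^2+|c|^2|\zeta|)$. Put
\[
f=\tfrac12\big(g(|a|,|c^+|)-g(|a|,0)\big)\big(|v|^2-|w|^2\big).
\]
Then $\im\dot\zeta=\lambda(\bar\zeta+f)$ up to small errors. More precisely, as long as $\rho(t)\le2\delta$,
\begin{equation}\label{saddle}
\dot x=x+f+N_1,\qquad\dot y=-y-f+N_2,\qquad y(0)=0,\qquad|N_i|\le C_1|\zeta|^2+\sigma^{1.9}\rho.
\end{equation}
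By \eqref{positive} and \eqref{probe},
\begin{equation}\label{force}
C^{-1}|c^+|^2\le f\le C|c^+|^2\le\sigma^{1.9}.
\end{equation}
We take $\delta\le\frac1{10}$ so small that also $2C_1\delta\le\frac18$. For the solution of \eqref{data}, we let $x_j$ and $\rho_j$ be defined from $\zeta_j$ as $x$ and $\rho$ are defined from $\zeta$.

\begin{Lemma}\label{standing}
For each $n\ge J$ there is $\xi$ such that $|\xi_j|\le\sigma^{3.5}$ and $\rho_j(T)\le\eta_0$ for all $j\in[J,n]$.
\end{Lemma}

\begin{proof}
\step1 Let $\Theta\colon[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,\eta_0]$ and equal to $0$ on $[2\eta_0,\infty)$. For $\xi$ in the cube $\{|\xi_j|\le\eta_0\}$, put $t_j=\int_0^T\Theta(\rho_j(t))\,\df t$. This number depends continuously on $\xi$. Since $\rho_j$ is nondecreasing, we have $\rho_j(t_j)\le2\eta_0$, and either $t_j=T$ or $\rho_j(t_j)\ge\eta_0$.

Take the chain from Proposition~\ref{averaging} for the index $j$. On $[0,t_j]$ it satisfies \eqref{saddle} with $f+|N_i|\le2\sigma^{1.9}$. If $|\xi_j|=\eta_0$, it follows that $x_j(t_j)$ has the sign of $\xi_j$. By the Poincar\'e--Miranda theorem, there is $\xi$ with $x_j(t_j)=0$ for all $j$.

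For this $\xi$, integrate the equation for $x$ backwards from $t_j$ and the equation for $y$ forwards from $0$. This gives $\rho_j(t_j)\lesssim\sigma^{1.9}$, which is less than $\eta_0$. Hence $t_j=T$ and $\rho_j(T)\le\eta_0$ for all $j$.

\step2 Since this bound also holds for $j+1$, or else storey $1$ is empty, \eqref{probe} gives $|c^+|\lesssim\sigma T\eta_0$ on $[0,T/\Lambda]=[0,\tau]$. So $f\le\sigma^5$ there. Also $|N_1|\lesssim\sigma^{3.6}$ on $[0,T]$. Consequently,
\[
|\xi_j|\le\eta+e^{-T}|x(T)|+\int_0^Te^{-t}(f+|N_1|)\,\df t\lesssim\sigma^4+\sigma^5+e^{-\tau}+\sigma^{3.6},
\]
and $|\xi_j|\le\sigma^{3.5}$ for small $\sigma$.
\end{proof}

\begin{Lemma}\label{falling}
Let $J\le j<n$ and $|\xi_j|\le\sigma^{3.5}$. If $\rho_{j+1}(\tau)\ge\delta$, then $\rho_j(\tau)\ge\delta$.
\end{Lemma}

\begin{proof}
Suppose that $\rho_j(\tau)<\delta$, and take the chain for the index $j$. Then \eqref{saddle} holds on $[0,\tau]$, and so
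\[
|\zeta(t)|\le e^{t-\tau}+\int_0^\tau e^{-|t-s|}\big(2\sigma^{1.9}+\tfrac18|\zeta(s)|\big)\,\df s.
\]
Divide by the weight $\sigma^{1.9}+e^{(t-\tau)/2}$ and take the supremum. As $\int_\R e^{-|s|+s/2}\df s=\frac83$, the term containing $\zeta$ on the right can be absorbed. This gives $|\zeta|\lesssim\sigma^{1.9}$, and hence $|N_1|\lesssim\sigma^{3.8}$, on $[0,\tau/2]$. Therefore
\begin{equation}\label{upper}
\int_0^{\tau/2}e^{-t}f\,\df t=e^{-\tau/2}x(\tau/2)-x(0)-\int_0^{\tau/2}e^{-t}N_1\,\df t\le2\sigma^{3.5}.
\end{equation}

On the other hand, there is $t_0\le\tau$ with $|\zeta(a_1,b_1)(t_0)|\ge\delta/2$, and thus $|(a_1-b_1)(t_0)|\ge\delta$. Let $\tilde c(t)=c_1(t)\exp(\im\int_{t_0}^t\kappa_1)$. By \eqref{chain}, the derivative of $\tilde c$ is $\sigma$ times a function which has a bounded Lipschitz constant and has modulus at least $\delta$ at $t_0$. So $|\tilde c(t)-\tilde c(t')|\ge\frac12\sigma\delta|t-t'|$ on an interval $[t_0,t_0+h]$, where $h\in(0,1]$ does not depend on $\sigma$. It follows that $\int_{t_0}^{t_0+1}|c_1|^2\gtrsim\sigma^2$. By \eqref{force} and $\Lambda\ge8$,
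\[
\int_0^{\tau/2}e^{-t}f\,\df t\gtrsim e^{-\tau/\Lambda}\sigma^2\ge\sigma^3.
\]
For small $\sigma$ this contradicts \eqref{upper}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{counter}]
For $n>J$, let $\xi^n$ be given by Lemma~\ref{standing}. Let $\tilde\xi^n$ be obtained from $\xi^n$ by replacing its last entry by $\frac12$. Let $u^n$ and $\tilde u^n$ be the corresponding solutions of \eqref{data}. For $\tilde u^n$ we have $\rho_n(0)\ge2^{-3/2}-2\eta\ge\delta$. By Lemma~\ref{falling} and downward induction, for all $j\in[J,n]$,
\begin{equation}\label{apart}
\rho_j(\tau)\le\eta_0<\delta\quad\text{for }u^n,\qquad\rho_j(\tau)\ge\delta\quad\text{for }\tilde u^n.
\end{equation}

Along a subsequence, each entry of $\xi^n$ converges. The terms in \eqref{data} are orthogonal with squared norms $O(2^{-k})$. Hence $u^n(0)$ and $\tilde u^n(0)$ converge in $H^1_0(M)$ to the same function $u_0$, and $\norm{\nabla u_0}_2^2\le4E_02^{-J}$ is as small as we wish.

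By \eqref{global}, both sequences are bounded in $H^1_0$ and Lipschitz in $H^{-1}$. The embedding $H^1_0(M)\subset L^{\alpha+1}(M)$ is compact. So a further subsequence converges in $L^{\alpha+1}$, locally uniformly in time, to solutions $u$ and $\tilde u$ of the untruncated equation with data $u_0$. Mass conservation passes to the limit, and the energy inequality follows by lower semicontinuity. The inequalities \eqref{apart} also pass to the limit. Thus $u\ne\tilde u$ on $[0,\tau\Lambda^{-j}]$ for every $j\ge J$.

If the $e_m$ are constants, multiply $u$ and $\tilde u$ by $\exp(-\im\sum_me_m\beta_m)$. This gives two solutions of \eqref{NLS}. Their laws differ, because $\zeta_j$ is invariant under phases.
\end{proof}

\section{Examples}\label{examples}

\subsection{The noise}
The result of \cite{H} is derived under the assumption that the multiplication operators $B_mv=e_mv$ satisfy $\sum_m\norm{B_m}_{\mathcal L(H)}^2+\norm{B_m}_{\mathcal L(E_A)}^2<\infty$. This implies \eqref{noise}, since $v\nabla e_m=\nabla(e_mv)-e_m\nabla v$. Condition \eqref{noise} also holds on every $M$ if $\sum_m(e_m^2+|\nabla e_m|^2)$ is bounded. This includes spatially homogeneous noise on $\R^d$.

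\subsection{The defocusing equation}
Theorem~\ref{existence}\,i) applies, for all powers, to Neumann conditions on domains with cusps or fractal boundary. It also applies to hyperbolic space and to incomplete manifolds. These cases lie outside the main theorem of \cite{H}.

\subsection{The focusing equation}
By Young's inequality, \eqref{GN} follows from any bound $\norm v_{\alpha+1}^{\alpha+1}\lesssim\norm v_2^{\alpha+1-b}\norm v_{E_A}^b$ with $b<2$. This is the focusing hypothesis of \cite{H}. It holds for $\alpha<1+4/d$ in all the settings considered there.

Now let $\alpha=1+4/d$, and let $A$ be the Dirichlet Laplacian on any open subset of $\R^d$. Let $\mathcal Q$ be the positive radial solution of $-\Delta\mathcal Q+\mathcal Q=\mathcal Q^\alpha$ in $H^1(\R^d)$. Weinstein's sharp inequality \cite{W} gives \eqref{GN} with $\theta=(\norm{u_0}_2/\norm{\mathcal Q}_2)^{4/d}$. So Theorem~\ref{existence} applies whenever $\norm{u_0}_2<\norm{\mathcal Q}_2$.

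\end{document}
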